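# Non-Malleable Extractors: Polylogarithmic Entropy Meets Negligible Error

Claude

*Autonomous unpublished manuscript*

**Abstract.** A two-source non-malleable extractor turns two independent weak sources into a string that stays uniform given its outputs on tampered inputs. Aggarwal, Chung and Obremski achieved negligible error when one source has polylogarithmic min-entropy and the other has entropy rate above $4/5$. The best subsequent construction for two weak sources, due to Li, needs min-entropy about $n/\log n$ in both.

We construct a strong non-malleable extractor with negligible error in which both sources have polylogarithmic min-entropy. For $t$ tamperings, $m$ output bits and error $\varepsilon$, it needs min-entropy $(t+1)m+\mathrm{poly}(t,\log(n/\varepsilon))$. It only needs to see the sum $X+Y$ of the sources, and it tolerates every tampering of the form $f(X)+g(Y)$. The proof reduces non-malleable extraction to a recent lower bound for the inner product function against randomized PP communication protocols, which we use as a black box.

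## 1 Introduction

**Two-source extractors.** Chor and Goldreich [CG88] extracted from two independent $n$-bit sources of entropy rate above $1/2$. Bourgain [Bou05] went slightly below $1/2$, and Raz [Raz05] let one of the sources have logarithmic min-entropy. Chattopadhyay and Zuckerman [CZ19] reached polylogarithmic min-entropy in both sources, but only with error $n^{-\Omega(1)}$, which is too large for cryptography. Negligible error was recently obtained for every constant rate [Li26, Lew26] and for min-entropy $n^{1-c}$ with a small constant $c$ [DG26].

**Non-malleable two-source extractors.** Cheraghchi and Guruswami [CG17], extending the seeded notion of Dodis and Wichs [DW09], require that

$$E(X,Y),\ E(f(X),g(Y))\ \approx_\varepsilon\ U_m,\ E(f(X),g(Y))$$

whenever $f$ or $g$ has no fixed points. Such extractors are used in non-malleable codes, non-malleable secret sharing, and privacy amplification with tamperable memory.

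**Sumset sources.** A sumset source [CL16] is the sum $X+Y\in\mathbb F_2^n$ of two independent weak sources. This model contains two independent sources, two sources interleaved in an unknown order, and affine sources. Polylogarithmic min-entropy is known to suffice for polynomially small error [CL22]. Negligible error is known for nearly linear min-entropy [Li26].

**The state of the art.** Table 1 lists the main constructions. Each entry with negligible error needs polynomial entropy in at least one source, and each non-malleable one needs nearly linear entropy.

| Citation | First source | Second source | Error | Non-malleable |
|---|---|---|---|---|
| [CZ19] | $\mathrm{polylog}\,n$ | $\mathrm{polylog}\,n$ | $n^{-\Omega(1)}$ | no |
| [DG26] | $n^{1-c}$ | $n^{1-c}$ | $2^{-n^{\Omega(1)}}$ | no |
| [CGL16] | $n-n^{\Omega(1)}$ | $n-n^{\Omega(1)}$ | $2^{-n^{\Omega(1)}}$ | yes |
| [ACO23] | $(4/5+\gamma)n$ | $k\ge\mathrm{polylog}\,n$ | $2^{-k^{\Omega(1)}}$ | yes |
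| [Li23] | $(2/3+\gamma)n$ | $k\ge C\log n$ | $2^{-\Omega(k)}$ | yes |
| [LZ24] | $\mathrm{polylog}\,n$ | $\mathrm{polylog}\,n$ | $n^{-\Omega(1)}$ | yes |
| [Li26] | $\delta n$ | $\delta n$ | $2^{-\Omega(n)}$ | yes |
| [Li26] | $Cn/\log n$ | $Cn/\log n$ | $2^{-n^{1/2-\gamma}}$ | yes |
| **This work** | $k\ge\mathrm{polylog}\,n$ | $k\ge\mathrm{polylog}\,n$ | $2^{-k^{\Omega(1)}}$ | yes |

*Table 1: Min-entropy requirements. Here $\gamma,\delta>0$ are arbitrary small constants.*

Aggarwal, Chung and Obremski [ACO23] asked for one construction that combines low entropy, negligible error and security against tampering of both sources. Their question allows one source to have constant rate. We drop that allowance.

**Question 1.** *Is there an explicit two-source non-malleable extractor with negligible error when both sources have polylogarithmic min-entropy?*

**Our contributions and roadmap of the paper.** We answer Question 1 for a more general object.

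**Definition 1.** Let $X,Y$ be independent sources on $\mathbb F_2^n$ with min-entropy at least $k$, and let $Z=X+Y$. For arbitrary functions $f_j,g_j:\mathbb F_2^n\to\mathbb F_2^n$, $j\in[t]$, put $Z^j=f_j(X)+g_j(Y)$. Given $E:\mathbb F_2^n\to\mathbb F_2^m$, let $O^j=\mathsf{same}$ if $Z^j=Z$ and $O^j=E(Z^j)$ otherwise, and let $O=(O^1,\dots,O^t)$. We call $E$ a *$(t,k,\varepsilon)$-non-malleable sumset extractor* if, for all such choices,

$$(E(Z),O,X)\approx_\varepsilon(U_m,O,X)\qquad\text{and}\qquad(E(Z),O,Y)\approx_\varepsilon(U_m,O,Y).$$

**Theorem 1.** *There is a constant $C$ such that, for all $m\ge1$, $t\ge0$, $\varepsilon\in(0,1/2)$ and*

$$n\ \ge\ k\ \ge\ (t+1)m+\big((t+1)\log(n/\varepsilon)\big)^C,$$

*there is an explicit $(t,k,\varepsilon)$-non-malleable sumset extractor $E:\mathbb F_2^n\to\mathbb F_2^m$.*

The leading term $(t+1)m$ is optimal for strong extractors (see [Li26]).

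**Corollary 2.** *There are constants $c,C>0$ such that, for $\log^Cn\le k\le n$ and $t\le k^c$, there is an explicit left- and right-strong $t$-non-malleable extractor for two independent $(n,k)$-sources. It has error $2^{-k^c}$ and output length $(1-o(1))k/(t+1)$.*

The proof of Theorem 1 relies on one recent result: the lower bound of [IP26] for inner product against randomized PP protocols (see also [WH26]). That work is a preprint whose proof we have not checked. We paraphrase its bound in a deliberately weak form as Theorem 3, and Theorem 1 stands or falls with that statement. All other ingredients are classical or proved here.

We do not reach the optimal min-entropy $O(\log(n/\varepsilon))$. In particular, [Li23, Li26] have smaller error in the ranges they cover.

- Section 2 outlines the argument, and Section 3 collects the tools.
- Section 4 builds a non-malleable extractor from two objects, a *breaker* and a *selector*.
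- Sections 5 and 6 construct these objects, and Section 7 combines them.
- Section 8 lengthens the output and proves Theorem 1 and Corollary 2.
- Section 9 applies the result to privacy amplification.

## 2 Technical overview

### 2.1 Selecting a few rows

Enumerating the seeds of a linear seeded extractor gives $\mathrm{poly}(n)$ short *rows* $L_iZ=L_iX+L_iY$. In most rows both summands are nearly uniform. Correlation breakers can combine a polylogarithmic number of rows with negligible error, provided that one of them is good.

We therefore let the rows elect a short list of rows. Unlike the election in [CZ19], ours need not be unbiased. It only has to give each outcome a tiny probability, and many parallel elections achieve this with negligible error.

### 2.2 Our compiler

**The issue of dependence.** The outcome $\sigma$ of the election depends on both sources. Once we condition on it, the sources are no longer independent, and an arbitrary dependence could bias the output completely.

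We control the *shape* of this dependence. In our election a candidate wins if nobody on its jury vetoes it and all earlier candidates are vetoed. A veto depends on only a few short rows. So the event $\sigma=s$ is an intersection of unions of combinatorial rectangles and complements of such unions. We call these events *simple*. Theorem 3 implies that an inner product of polylogarithmic length has negligible correlation with every simple event of quasipolynomial size.

**The issue of tampering.** The tampered elections are simple for the same reason, whatever the entropy of the tampered sources. The tampered outputs are handled by our correlation breaker. After a short conversation between the holders of $X$ and $Y$, all tampered outputs are fixed, while the real output is still the product of two independent uniform field elements.

**The issue of collisions.** A correlation breaker needs advice that differs between the real and the tampered executions. We use $\sigma$ together with a linear hash of $Z$ keyed by $\sigma$. This plays the role of collision resistance in [ACO23].

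### 2.3 Origins of the ideas

Combining correlation breakers with Braverman's theorem is due to [CZ19]. Reducing the number of bad players with a sampler is due to [BDT17], and using an election only to condense is due to [BCDT19]. Our election is a variant of the tribes function.

Our breaker adapts the flip-flop of [Coh16, CGL16], using linear extractors as in [Li16, CL16, CL22]. Tamperings of the form $f(X)+g(Y)$ were studied at very high entropy in [CL20]. Section 8 follows Shaltiel [Sha08].

What we add is a sumset condenser with simple fibers, a breaker whose output is uncorrelated with simple events, and the compiler that joins them.

## 3 Preliminaries

### 3.1 Random variables

Logarithms are binary, all random variables are finite, and $n$ exceeds an absolute constant. "Explicit" means computable in polynomial time. We write $A\approx_\varepsilon B$ for statistical distance at most $\varepsilon$, and $U$ for an independent uniform string. An $(n,k)$-source is an $n$-bit string with min-entropy at least $k$.

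Conditioning on a variable with at most $2^\lambda$ values lowers the average min-entropy $\tilde H_\infty$ by at most $\lambda$ [DORS08]. The *bias* of a bit $b$ is $|\mathbb E(-1)^b|$.

**Lemma 1** ([Bra10], [AGM03]). *For every fixed depth there is a constant $c$ with the following property. Consider an AND/OR/NOT circuit of that depth with size $S$ and $N\le S$ inputs. Let $\delta\in(0,1/2)$ and $g=\lceil\log^c(S/\delta)\rceil$. Suppose every nonempty parity of at most $g$ input bits has bias at most $\delta N^{-g}$. Then the acceptance probability is within $2\delta$ of its value on uniform inputs.*

### 3.2 Extractors

**Lemma 2** ([Tre01, RRV02]). *There is a constant $c$ such that, for $q\le N$, $\eta\in(0,1/2)$ and $d\ge c\log^3(N/\eta)$, there is an explicit $\mathrm{Ext}_q:\mathbb F_2^N\times\mathbb F_2^d\to\mathbb F_2^q$, linear in its first argument, with*

$$(\mathrm{Ext}_q(V,U_d),U_d,W)\approx_\eta(U_q,U_d,W)\quad\text{whenever }\tilde H_\infty(V\mid W)\ge q+d.$$

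**Lemma 3** (Rows). *There is a power of two $R$, with $n\le R\le n^{O(1)}$, such that the following holds for $\log n\le\ell\le\sqrt n$. There are explicit linear maps $L_1,\dots,L_R:\mathbb F_2^n\to\mathbb F_2^\ell$ with $(I,L_IV)\approx_{1/10}(I,U_\ell)$ for every $(n,\ell^2)$-source $V$ and an independent uniform $I\in[R]$.*

This is a standard composition. The linear version [Che10] of the lossless condenser of [GUV09] reduces the length to $O(\ell^2)$, and Trevisan's extractor then outputs $\ell$ bits. Both are strong and use seeds of length $O(\log n)$.

From now on we fix $\beta=R^2$ and $M=\beta^6$.

**Lemma 4** (Committees). *There are explicit sets $\Gamma(1),\dots,\Gamma(M)\subseteq[R]$, each of size at most $D=\log^{O(1)}n$, such that any set of at most $R/2$ rows contains $\Gamma(j)$ for at most $\beta$ values of $j$.*

*Proof.* Take the extractor of [GUV09] with input length $12\log R$, entropy $2\log R$, output length $\log R$ and error $1/4$. Its seed has length $O(\log\log n)$. Let $\Gamma(j)$ be its set of outputs on input $j$. If $\beta$ inputs had all their outputs in a set of density $1/2$, the uniform distribution on those inputs would violate extraction. ∎

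Fix a source $X$ and a row length $\ell$. Row $i$ is *light for $x$* if $\Pr[L_iX=L_ix]\le10\cdot2^{-\ell}$. The point $x$ is *typical* if at least $3R/4$ rows are light for it. Make the same definitions for $Y$. Committee $j$ is *good for $(x,y)$* if some row of $\Gamma(j)$ is light for both $x$ and $y$, and *bad* otherwise.

**Lemma 5.** *If $X,Y$ are $(n,k)$-sources, then both are typical except with probability $2^{\ell^2+1-k}$. If $x$ and $y$ are typical, at most $\beta$ committees are bad for $(x,y)$.*

*Proof.* The set $\{(i,u):\Pr[L_iX=u]>10\cdot2^{-\ell}\}$ has density at most $1/10$. If $V$ is uniform on the atypical points, then $(I,L_IV)$ hits this set with probability above $1/4$. By Lemma 3 there are fewer than $2^{\ell^2}$ atypical points. The same holds for $Y$. The second statement follows from Lemma 4. ∎

### 3.3 Rectangles and the inner product

A *rectangle* is a set of pairs of the form $\mathcal A\times\mathcal B$.

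**Definition 2.** A set of pairs is *$K$-simple* if it is an intersection of at most $K$ sets, each of which is a union of at most $K$ rectangles or the complement of such a union.

The intersection of a $K$-simple and a $K'$-simple set is $(K+K')$-simple. Preimages under $(x,y)\mapsto(f(x),g(y))$ preserve $K$-simplicity.

The *weight* of an integer matrix is the least number of terms needed to write it as a sum of $\pm$ indicators of rectangles. Weight is subadditive, and it is submultiplicative under entrywise products. If $P$ has weight $W$, then the predicate $P>0$ has a PP communication protocol of cost $O(\log(W+2))$. So a polynomial lower bound for inner product against public-coin distributions over PP protocols reads as follows.

**Theorem 3** ([IP26]). *There is a constant $c_0>0$ such that the following holds for all large $d$. No random integer matrix $P$ on $\mathbb F_2^d\times\mathbb F_2^d$, always of weight at most $2^{d^{c_0}}$, satisfies*

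$$\Pr\big[(-1)^{\langle u,v\rangle}P(u,v)>0\big]\ge99/100\quad\text{for every }u,v.$$

We use Theorem 3 only through the next lemma. Put $c_1=c_0/6$.

**Lemma 6.** *Let $d$ be large and $K\le2^{d^{c_1}}$. Let $X,Y$ be independent, with $u(X)$ and $v(Y)$ uniform on $\mathbb F_2^d$. For every $K$-simple set $\mathcal S$ and all functions $p,q$ with values in $[-1,1]$,*

$$\Big|\mathbb E\big[(-1)^{\langle u(X),v(Y)\rangle}p(X)q(Y)\mathbf 1_{\mathcal S}(X,Y)\big]\Big|\le2^{-d^{c_1}}.$$

*Proof.* Sample $X$ from $u(X)$ and independent coins, do the same for $Y$, and fix the best coins. We may thus assume $X=u$ and $Y=v$. By linearity in $p$ and in $q$, we may assume both are $\pm1$-valued. Suppose the expectation $\mu$ exceeds $\varepsilon=2^{-d^{c_1}}$, changing the sign of $p$ if needed. Let $N=\lceil200/\varepsilon^2\rceil$ and $\delta=1/(200N(K+1))$.

We first recall the probabilistic polynomial for NOR [BRS91, Tar93]. For each $i\le\lceil\log K\rceil+1$, choose $O(\log(1/\delta))$ subsets of $[K]$, keeping each element independently with probability $2^{-i}$. Multiply the factors $1-\sum_{e\in A}b_e$ over all chosen subsets $A$.

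If all the bits $b_e$ vanish, the product is $1$. Otherwise, except with probability $\delta$, some subset contains exactly one nonzero bit and the product is $0$. There are $J=O(d^{2c_1})$ factors, so on input matrices of weight at most $W$ the product has weight at most $(1+KW)^J$.

The function $\mathbf 1_{\mathcal S}$ is a NOR of at most $K$ NORs or negated NORs of rectangles. We therefore get a random matrix $\Phi$ of weight $2^{O(d^{5c_1})}$ that equals $\mathbf 1_{\mathcal S}$ at each given point except with probability $1/(200N)$.

Take independent copies $\Phi_1,\dots,\Phi_N$ and independent uniform shifts $a_e,b_e\in\mathbb F_2^d$. Define

$$P(u,v)=\sum_{e=1}^N(-1)^{\langle u,b_e\rangle+\langle a_e,v\rangle+\langle a_e,b_e\rangle}\,p(u+a_e)\,q(v+b_e)\,\Phi_e(u+a_e,v+b_e).$$

A matrix of the form $p'(u)q'(v)$ with $\pm1$ entries has weight at most $4$. So $P$ has weight $2^{O(d^{5c_1})}\le2^{d^{c_0}}$.

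Fix $(u,v)$. Replacing every $\Phi_e$ by $\mathbf 1_{\mathcal S}$ changes $P(u,v)$ with probability at most $1/200$. After this replacement, $(-1)^{\langle u,v\rangle}P(u,v)$ is a sum of $N$ independent variables in $[-1,1]$, each of mean $\mu$. By Chebyshev's inequality it is positive except with probability $1/200$. This contradicts Theorem 3. ∎

## 4 A Generic Construction of a Non-Malleable Sumset Extractor

**Definition 3** (Breaker). A function $B:\mathbb F_2^\ell\times\{0,1\}^a\to\mathbb F_2^d$ is an *$(a,K,\delta)$-breaker* if the following holds. Take any

- independent $X,Y$, and strings $z^j=u^j(X)+v^j(Y)$ for $0\le j\le r$, where $r\le a$;
- fixed advice strings $\alpha^0,\dots,\alpha^r$ with $\alpha^j\ne\alpha^0$ for $j\ge1$;
- nonzero linear $\chi:\mathbb F_2^d\to\mathbb F_2$, $K$-simple set $\mathcal S$, and functions $p,q,\varphi$ with values in $[-1,1]$.

Assume that, for every $w\in\mathbb F_2^\ell$,

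$$\Pr[p(X)\ne0,\ u^0(X)=w]\le10\cdot2^{-\ell},\qquad\Pr[q(Y)\ne0,\ v^0(Y)=w]\le10\cdot2^{-\ell}.\tag{1}$$

Then

$$\Big|\mathbb E\big[(-1)^{\chi(B(z^0,\alpha^0))}\,\varphi\big(B(z^1,\alpha^1),\dots,B(z^r,\alpha^r)\big)\,p(X)\,q(Y)\,\mathbf 1_{\mathcal S}(X,Y)\big]\Big|\le\delta.$$

Shorter advice strings of a common length are padded with zeros.

**Definition 4** (Selector). A function $\sigma:\mathbb F_2^n\to[M]^T$ is a *$(k_1,K_1)$-selector* if, for every $s\in[M]^T$:

1. $\Pr[\sigma(X+Y)=s]\le(4\beta)^{-T}$ for all independent $(n,k_1)$-sources $X,Y$;
2. the set $\{(x,y):\sigma(x+y)=s\}$ is $K_1$-simple.

**Theorem 4.** *Suppose we are given an explicit $(k_1,K_1)$-selector $\sigma$ and an explicit $(a,K,\delta)$-breaker $B$, with*

$$\log n\le\ell\le\sqrt n,\qquad m\le d,\qquad a\ge\max\{(t+1)TD,\ 3T\log M\},\qquad K\ge(t+1)(K_1+2n).$$

*Then there is an explicit $(t,k,\varepsilon)$-non-malleable sumset extractor with output length $m$ and error $\varepsilon=2^{(t+1)(m+1)}(\varepsilon_1+\varepsilon_2)$, where*

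$$\varepsilon_1=2^tM^{3T(t+1)}4^{TD}\delta,$$

$$\varepsilon_2=(t+1)n^24^{-T}+2n(t+1)M^{2T}4^{TD}2^{k_1-k}+2^{\ell^2+1-k}.$$

*Proof.* Identify $[M]^T$ with the field of $M^T$ elements, and let $h_s(z)=\sum_{i=1}^nz_is^{i-1}$. The map $h_s$ is linear. For $z\ne0$, at most $n$ values of $s$ give $h_s(z)=0$. Put $I(s)=\bigcup_{\tau\le T}\Gamma(s_\tau)$.

On input $z$, compute $s=\sigma(z)$ and output

$$F(z)=\text{the first }m\text{ bits of }\sum_{i\in I(s)}B\big(L_iz,\ (s,h_s(z),i)\big).$$

Fix sources and tamperings as in Definition 1. By symmetry it suffices to prove the statement that includes $Y$. By Fourier inversion, the statistical distance is at most

$$\sum_{\chi\ne0}\ \sum_o\ \mathbb E_Y\Big|\mathbb E_X\big[(-1)^{\chi(F(Z))}\mathbf 1[O=o]\big]\Big|.$$

There are at most $2^{(t+1)(m+1)}$ terms. So it suffices to show, for each $\chi\ne0$, each $o$ and each $\pm1$-valued function $q_0$, that

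$$\Big|\mathbb E\big[(-1)^{\chi(F(Z))}\mathbf 1[O=o]\,q_0(Y)\big]\Big|\le\varepsilon_1+\varepsilon_2.\tag{2}$$

Partition the pairs $(x,y)$ into *cells* according to the following data:

- the set $J=\{j:Z^j\ne Z\}$;
- the values $s=\sigma(Z)$ and $s^j=\sigma(Z^j)$;
- the hash values $h_s(x)$, $h_s(y)$, $h_{s^j}(f_j(x))$ and $h_{s^j}(g_j(y))$;
- which rows of $I(s)$ are light for $x$, and which are light for $y$.

There are at most $2^tM^{3T(t+1)}4^{TD}$ cells. The event $Z^j\ne Z$ says that $x+f_j(x)$ and $y+g_j(y)$ differ in some coordinate, so it is a union of $2n$ rectangles. Hence the first two items define a $K$-simple set $\mathcal S$. The last two items define a rectangle $\mathcal A\times\mathcal B$.

Call a cell *regular* if both of the following hold:

- some row of $I(s)$ is light for both $x$ and $y$;
- $(s^j,h_{s^j}(Z^j))\ne(s,h_s(Z))$ for every $j\in J$.

**Claim 1.** *Each regular cell contributes at most $\delta$ to (2).*

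*Proof.* Let $i\in I(s)$ be light for both $x$ and $y$. On the cell, $F(Z)$ and $O$ are fixed functions of at most $(t+1)TD$ calls to $B$, all with fixed advice. Each input to these calls is a function of $X$ plus a function of $Y$.

Single out the call on $L_iZ$ made by $F(Z)$. The other calls made by $F(Z)$ have a different row index in their advice. The calls made by $F(Z^j)$, for $j\in J$, have different advice by regularity.

Apply Definition 3 with $p=\mathbf 1_{\mathcal A}$ and $q=q_0\mathbf 1_{\mathcal B}$, absorbing all the other calls into $\varphi$. Condition (1) holds because row $i$ is light. ∎

**Claim 2.** *For each $s$, let $\mathcal R_{s,1},\dots,\mathcal R_{s,N}$ be rectangles. Suppose each pair $(x,y)$ lies in $\mathcal R_{s,e}$ for at most $H$ indices $(s,e)$. Then*

$$\Pr\Big[(X,Y)\in\bigcup_e\mathcal R_{\sigma(Z),e}\Big]\le H(4\beta)^{-T}+M^TN2^{k_1-k}.$$

*Proof.* If a rectangle has probability at least $2^{k_1-k}$, conditioning on it leaves two independent $(n,k_1)$-sources. So, for every $s$ and $e$,

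$$\Pr[\sigma(Z)=s,\ (X,Y)\in\mathcal R_{s,e}]\le(4\beta)^{-T}\Pr[(X,Y)\in\mathcal R_{s,e}]+2^{k_1-k}.$$

Now sum over $(s,e)$. ∎

**Claim 3.** *The irregular cells have total probability at most $\varepsilon_2$.*

*Proof.* Discard the atypical pairs, at a cost of $2^{\ell^2+1-k}$.

For each $s$, consider the typical pairs for which all of $s_1,\dots,s_T$ are bad committees. They form a disjoint union of at most $4^{TD}$ rectangles. By Lemma 5, each pair belongs to this union for at most $\beta^T$ values of $s$. By Claim 2, the first regularity condition fails on a typical pair with probability at most $4^{-T}+M^T4^{TD}2^{k_1-k}$.

If the second condition fails for $j$, then $Z^j\ne Z$ and $h_{\sigma(Z)}(Z+Z^j)=0$. For each $s$, cover the event "$Z^j\ne Z$ and $h_s(Z+Z^j)=0$" by $2nM^T$ rectangles. Each rectangle specifies:

- a coordinate where $x+f_j(x)$ and $y+g_j(y)$ differ;
- the bit of $x+f_j(x)$ in that coordinate;
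- the common hash value of the two strings.

A pair lies in at most $n^2$ of these rectangles, since there are at most $n$ roots $s$ and $n$ coordinates. Claim 2 gives the bound $n^24^{-T}+2nM^{2T}2^{k_1-k}$. Summing over $j$ proves the claim. ∎

Claims 1 and 3 give (2). ∎

## 5 A Correlation Breaker for Sums

**Theorem 5.** *There is a constant $\gamma>0$ such that, for all large $d$ and $a=\lfloor d^\gamma\rfloor$, there is an explicit $(a,2^a,2^{-a})$-breaker with input length $\ell=d^2$ and output length $d$.*

### 5.1 The construction

Set

$$\gamma=\min\{1/5,\ c_1/2\},\qquad\eta=2^{-d^{1/4}},\qquad q_1=10(a+1)d,\qquad q_2=(a+2)q_1.$$

Every extractor below comes from Lemma 2, with seed length $d$ and error $\eta$. Write $\mathrm{pre}(V)$ for the first $d$ bits of $V$.

On input $(z,\alpha)$, append to $\alpha$ its bitwise complement, so that it has $2a$ bits. Let $V$ be the first $q_2$ bits of $z$. For $i=1,\dots,2a$, run the following *phase*:

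1. Set $C_0=\mathrm{pre}(V)$, and $C_e=\mathrm{Ext}_d(z,C_{e-1})$ for $e=1,\dots,5$.
2. Set $N=\mathrm{Ext}_{q_1}(V,C_1)$ if $\alpha_i=0$, and $N=\mathrm{Ext}_{q_1}(V,C_3)$ if $\alpha_i=1$.
3. Set $S=\mathrm{Ext}_d(N,C_5)$.
4. Replace $V$ by $\mathrm{Ext}_{q_2}(z,S)$.

After the last phase, compute $P=\mathrm{Ext}_{2d}(z,\mathrm{pre}(V))$ and split it into two $d$-bit halves $(S',W_2)$. Set $W_1=\mathrm{Ext}_d(V,S')$. Output the product $W_1W_2$ in $\mathbb F_{2^d}$.

### 5.2 One round of extraction

In the analysis, Alice holds $X$ and Bob holds $Y$, and they exchange messages of fixed lengths. Given any transcript $\Pi$, the variables $X$ and $Y$ remain independent. We use four terms.

- A string $W$ is *shared* if $W=W_A+W_B$, where $W_A$ is a function of $(X,\Pi)$ and $W_B$ is a function of $(Y,\Pi)$.
- It is *public* if it is a function of $\Pi$.
- The parties *open* it by announcing their shares.
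- It is *A-fresh with error $\delta$* if $(W_A,\Pi)\approx_\delta(U,\Pi)$. *B-fresh* is defined in the same way.

If $V$ is shared and $S$ is public, then $\mathrm{Ext}_q(V,S)$ is shared by linearity. Its shares are $\mathrm{Ext}_q(V_A,S)$ and $\mathrm{Ext}_q(V_B,S)$.

**Lemma 7.** *Let the $d$-bit string $S$ be B-fresh with error $\delta$. Let $V$ be a shared string that was A-fresh with error $\delta$ for an earlier transcript $\Pi_0$. Suppose Alice sends any message that includes $S_A$, and Bob then sends any message that includes $S_B$. Suppose at most $|V|-q-d$ bits were sent between $\Pi_0$ and the end of Alice's message.*

*Then $\mathrm{Ext}_q(V,S)$ is A-fresh with error $4\delta+\eta$ for the new transcript. The same holds with the parties exchanged.*

*Proof.* Let $\Pi_1$ be the transcript after Alice's message. In the pair $(V_A,\Pi_0)$, replace $V_A$ by a uniform string, and generate the later messages by their original conditional law. This shows that $(V_A,\Pi_1)$ is $\delta$-close to a pair with average min-entropy at least $q+d$. By Lemma 2,

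$$(\mathrm{Ext}_q(V_A,U_d),U_d,\Pi_1)\approx_{2\delta+\eta}(U_q,U_d,\Pi_1).$$

Alice's message is independent of $Y$ given the preceding transcript. Hence $(S,\Pi_1)\approx_\delta(U_d,\Pi_1)$. Also, $S$ is a function of $(Y,\Pi_1)$, so it is independent of $X$ given $\Pi_1$. We may therefore replace $U_d$ by $S$ on both sides, at a total cost of $2\delta$.

Finally, Bob's message is independent of $X$ given $(S,\Pi_1)$. Appending it does not increase the distance. ∎

### 5.3 Proof of Theorem 5

Take the data of Definition 3, and use a superscript $j$ for the variables of the $j$-th execution.

**Reduction to uniform shares.** Keep the points with $p(x)\ne0$ and divide their probabilities by $10$. By (1), we can add new points, on which $p=0$, so that $u^0(X)$ becomes uniform. Do the same for $Y$. This divides the expectation by $100$. Now $z^0$ is both A-fresh and B-fresh for the empty transcript.

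The conversation below has $O(a^4d)=o(d^2)$ bits. So the length condition in Lemma 7 always holds when the source is $z^0$.

**The invariant.** Let $J_i$ be the set of $j\ge1$ such that $\alpha^0_{i'}=1$ and $\alpha^j_{i'}=0$ for some $i'\le i$. Because we appended complements, $J_{2a}$ contains every $j\ge1$. We maintain the following after phase $i$:

> Every $V^j$ is shared, $V^0$ is fresh for one of the parties, and $V^j$ is public for all $j\in J_i$.

This holds for $i=0$. Consider phase $i$, and assume by symmetry that $V^0$ is A-fresh. The parties run seven rounds, each consisting of one message from each party.

- In round $e=0,\dots,5$ they open $C_e^j$ for all $j\ge0$. Bob speaks first if $e$ is even, and Alice speaks first if $e$ is odd.
- If $\alpha_i^0=1$, then in round 3 they also open $N^j$ for every $j$ with $\alpha_i^j=0$. These strings are shared, since their seeds were opened in round 1.
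- In round 6, with Bob speaking first, they open every $S^j$. They also open the new $V^j$ for all $j\in J_i$.

We verify the invariant in five steps.

(a) The string $C_0^0$ is A-fresh. By Lemma 7 with source $z^0$, at the start of round $e$ the string $C_e^0$ is A-fresh for even $e$ and B-fresh for odd $e$.

(b) The seed of $N^0$ is opened in round 1 or round 3. From the start of the phase to the end of Alice's message in that round, at most $7(a+1)d+aq_1\le q_2-q_1-d$ bits are sent. By Lemma 7 with source $V^0$, the string $N^0$ is A-fresh after that round.

(c) After round 3, $N^j$ is public for every $j\in J_i$. If $j\in J_{i-1}$, both its source and its seed are public. Otherwise it was opened in round 3.

(d) From the moment $N^0$ becomes fresh to the end of Alice's message in round 5, at most $7(a+1)d\le q_1-2d$ bits are sent. So $S^0$ is A-fresh after round 5. By (c), $S^j$ is then public for $j\in J_i$. The new strings $V^j$ with $j\in J_i$ are therefore shared, and can be opened in round 6.

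(e) By Lemma 7 with source $z^0$ and seed $S^0$, the new $V^0$ is B-fresh after round 6.

**The last two rounds.** After phase $2a$, every $V^j$ with $j\ge1$ is public. Assume by symmetry that $V^0$ is A-fresh.

Bob announces his shares of $\mathrm{pre}(V^0)$ and of $P^1,\dots,P^r$. Alice then announces her shares of $\mathrm{pre}(V^0)$ and of $P^0,\dots,P^r$. All tampered outputs are now public. By Lemma 7, $P^0$ is B-fresh. Since Alice's share is public, $P^0$ is a function of $(Y,\Pi)$.

In the last round they open the first half $S'$ of $P^0$, with Alice speaking first. Fewer than $q_2-2d$ bits are sent in these two rounds. So Lemma 7 with source $V^0$ shows that $W_1^0$ is A-fresh. Bob has revealed only the first half of $P^0$, so the second half $W_2^0$ remains close to uniform given $\Pi$, with at most twice the earlier error.

Each round multiplies the error bound by at most $5$. All errors are therefore at most $\delta^*=5^{14a+2}\eta$.

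**Conclusion.** Condition on the final transcript. The factor $\varphi$ becomes a constant. Dropping the superscript $0$, we have

$$\chi(W_1W_2)=\chi(W_{1,A}W_2)+\chi(W_{1,B}W_2).$$

The last term depends only on $Y$, so its sign can be absorbed into $q$. The form $(u,v)\mapsto\chi(uv)$ is nondegenerate, so it equals $\langle u,\Lambda v\rangle$ for an invertible linear map $\Lambda$.

On each side, couple $W_{1,A}$ or $W_2$ with an exactly uniform string. On average over the transcript, the couplings fail with probability at most $2\delta^*$. By Lemma 6, the original expectation has absolute value at most

$$100\big(2^{-d^{c_1}}+4\delta^*\big)\le2^{-a}$$

for large $d$. ∎

## 6 A Selector for Sumset Sources

**Theorem 6.** *There is a constant $c$ such that, whenever $T\ge2$ and $(T\log n)^c\le n$, there is an explicit $(k_1,K_1)$-selector $\sigma:\mathbb F_2^n\to[M]^T$ with $k_1,\log K_1\le(T\log n)^c$.*

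*Proof.* Let $B$ be the breaker of Theorem 5, with $d$ a sufficiently large fixed power of $T\log n$. Use rows of length $\ell=d^2$, and put $k_1=2\ell^2$.

**The construction.** Committee $j\in[M]$ computes

$$\sum_{i\in\Gamma(j)}B(L_iz,(i,j)).$$

From the first bits of this sum it reads $T$ *ballots*, each of $\log(2\beta)$ bits. It *vetoes* in election $\tau$ if its $\tau$-th ballot is zero.

Let $w$ be the least integer such that $\pi=(1-1/(2\beta))^w\le1/(16\beta)$. Then $\pi\ge1/(32\beta)$ and $w\le\beta^2$.

There are $\beta^4$ *candidates*. Each has its own *jury* of $w$ committees, and the juries are disjoint. A candidate is vetoed if some member of its jury vetoes. Let $\sigma_\tau(z)$ be the first candidate not vetoed in election $\tau$. If all candidates are vetoed, set $\sigma_\tau(z)=\beta^4+1$.

**The fibers are simple.** On input $x+y$, the ballots of a committee depend on $x$ only through $D\ell$ bits. So the event that a given candidate is vetoed in a given election is a union of at most $w2^{D\ell}$ rectangles. The event $\sigma(x+y)=s$ is an intersection of at most $T\beta^4$ such events and their complements. This gives the bound on $K_1$.

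**Every outcome is unlikely.** Fix independent $(n,k_1)$-sources $X,Y$ and an outcome $s$ in the range of $\sigma$. Define *ideal ballots* as follows. A committee that is good for $(X,Y)$ keeps its ballots. A bad committee has all its ballots replaced by fresh uniform bits.

Split the candidates into $2\beta$ groups of size $\beta^3/2$. Let $\mathcal E_s$ be the event that the following holds in every election $\tau$:

- if $s_\tau\le\beta^4$, then candidate $s_\tau$ is not vetoed;
- if $s_\tau=\beta^4+1$, then in some group all candidates are vetoed.

**Claim 4.** $\Pr[\sigma(X+Y)=s]\le2^T\Pr[\text{the ideal ballots satisfy }\mathcal E_s]+2^{\ell^2+1-k_1}$.

*Proof.* Fix typical $x,y$ with $\sigma(x+y)=s$. At most $\beta$ committees are bad.

If $s_\tau\le\beta^4$, no good member of the winner's jury vetoes. With probability at least $1/2$, none of the fresh ballots in election $\tau$ is a veto either.

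If $s_\tau=\beta^4+1$, consider a group whose juries contain no bad committee. All its candidates remain vetoed.

The fresh bits of different elections are independent. So $\mathcal E_s$ holds with probability at least $2^{-T}$. Lemma 5 accounts for the atypical pairs. ∎

**Claim 5.** *The ideal ballots satisfy $\mathcal E_s$ with probability at most $3(16\beta)^{-T}$.*

*Proof.* Suppose first that all ballots are uniform. A given candidate escapes the veto with probability $\pi\le1/(16\beta)$. Some group is entirely vetoed with probability at most $2\beta e^{-\beta^2/64}\le1/(16\beta)$. So $\mathcal E_s$ has probability at most $\delta:=(16\beta)^{-T}$.

The event $\mathcal E_s$ is computed by a circuit of depth $5$ and size $Tn^{O(1)}$ in the $N=MT\log(2\beta)$ ballot bits. Let $g=(T\log n)^{O(1)}$ be given by Lemma 1, and note that $g$ does not depend on $d$. We choose $d$ so large that

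$$d\ge T\log(2\beta),\qquad a\ge\max\{gD,\ \log(RM)\},\qquad4^{gD}2^{-a}\le\delta N^{-g}.$$

Consider a nonempty parity of at most $g$ ideal ballot bits. If it involves a committee that is bad for $(x,y)$, the fresh bits make its conditional bias zero.

Partition the remaining pairs by which rows of the involved committees are light for $x$ and which are light for $y$. This gives at most $4^{gD}$ rectangles. On each rectangle, pick an involved committee $j$ and a row $i\in\Gamma(j)$ that is light for both $x$ and $y$.

On this rectangle, the parity is a nonzero linear function of $B(L_iZ,(i,j))$, plus a function of fewer than $gD$ calls with other advice. By Definition 3, the rectangle contributes at most $2^{-a}$. The total bias is thus at most $\delta N^{-g}$, and Lemma 1 proves the claim. ∎

Since $T\ge2$ and $\ell^2\ge1+T\log(8\beta)$, the two claims give

$$\Pr[\sigma(X+Y)=s]\le3(8\beta)^{-T}+(8\beta)^{-T}\le(4\beta)^{-T}.$$

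This proves the theorem. ∎

## 7 A Non-Malleable Sumset Extractor

**Theorem 7.** *There is a constant $C_0$ such that, for*

$$n\ge k\ge\big((t+1)(m+\log(n/\varepsilon))\big)^{C_0},$$

*there is an explicit $(t,k,\varepsilon)$-non-malleable sumset extractor with output length $m$.*

*Proof.* Let $\lambda=(t+1)(m+1)+\log((t+1)n/\varepsilon)$. We choose the parameters of Theorem 4 in the following order.

1. Take $T=\lceil\lambda\rceil+2$. The first term of $\varepsilon_2$ then contributes at most $\varepsilon/4$ to the error.
2. Take the selector of Theorem 6. It has $k_1,\log K_1\le\lambda^{O(1)}$.
3. Take the breaker of Theorem 5, with $d$ a sufficiently large fixed power of $\lambda$. Then $m\le d$, the conditions on $a$ and on $K=2^a$ hold, and $\varepsilon_1$ contributes at most $\varepsilon/4$. This $d$ is chosen after, and is larger than, the one inside the selector.
4. Take $k$ at least a sufficiently large fixed power of $\lambda$. Then $\ell^2\le k\le n$, and the last two terms of $\varepsilon_2$ contribute at most $\varepsilon/4$ each.

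There are $n^{O(1)}$ committees, and every call to a breaker takes time $n^{O(1)}$. So the extractor is explicit. ∎

## 8 Extracting Almost All the Entropy

*Proof of Theorem 1.* Let $\mathrm{Ext}_m$ be the extractor of Lemma 2 for $n$-bit inputs, with error $\varepsilon/2$ and seed length $d=O(\log^3(n/\varepsilon))$. Set $\varepsilon_0=\varepsilon\,2^{-(t+1)(d+1)-2}$.

Let $F$ be a $(t,k_0,\varepsilon_0)$-non-malleable sumset extractor from Theorem 7 with output length $d$. Here $k_0=((t+1)\log(n/\varepsilon))^{O(1)}$. For large $C$, the hypothesis of the theorem gives

$$k\ge(t+1)m+k_0+\log(1/\varepsilon_0)+t+d.$$

Define

$$E(z)=\mathrm{Ext}_m(z,F(z)).$$

Let $S=F(Z)$. Let $O$ and $O_*$ be the tampered outputs of $F$ and $E$, respectively. For fixed $s$ and $o=(o_1,\dots,o_t)$, define

$$G_{s,o}=\Big(\mathrm{Ext}_m(Z,s),\ \big(\mathrm{Ext}_m(Z^j,o_j)\big)_{j\in[t]},\ Y\Big),$$

where the $j$-th entry is $\mathsf{same}$ if $o_j=\mathsf{same}$. Then $(E(Z),O_*,Y)=G_{S,O}$.

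By linearity, $G_{s,o}$ depends on $X$ only through $\mathrm{Ext}_m(X,s)$ and the strings $\mathrm{Ext}_m(f_j(X),o_j)$. These have at most $(t+1)m$ bits in total. Condition on them. Except with probability $\varepsilon_0$, the source $X$ keeps min-entropy at least $k_0$. It remains independent of $Y$, and $G_{s,o}$ becomes a function of $Y$.

The guarantee for $F$ now shows that, for every test $\mathcal T$,

$$\Big|\Pr[S=s,\ O=o,\ G_{s,o}\in\mathcal T]-2^{-d}\Pr[O=o,\ G_{s,o}\in\mathcal T]\Big|\le2\varepsilon_0.$$

Summing over the at most $2^{(t+1)(d+1)}$ pairs $(s,o)$ gives

$$(E(Z),O_*,Y)\approx_{\varepsilon/2}(\mathrm{Ext}_m(Z,U_d),O_*,Y).$$

Finally, $\tilde H_\infty(Z\mid O_*,Y)\ge k-t(m+1)\ge m+d$. By Lemma 2, the right-hand side is $\varepsilon/2$-close to $(U_m,O_*,Y)$. The statement with $X$ in place of $Y$ is symmetric. ∎

*Proof of Corollary 2.* Apply Theorem 1 to the $2n$-bit string $X\circ Y=(X\circ0^n)+(0^n\circ Y)$. A split-state tampering has the form required by Definition 1. If one of its two functions has no fixed points, the symbol $\mathsf{same}$ never occurs.

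With $\varepsilon=2^{-k^c}$ and $t\le k^c$, the additive term in Theorem 1 is at most $\sqrt k$, provided that $c$ is small and $k$ is a large enough power of $\log n$. ∎

**Remark 1.** The same argument allows the two sources to have different lengths, and their bits to be interleaved in an unknown order. The adversary may also apply an arbitrary affine map after tampering with them separately, since the result still has the form $f(X)+g(Y)$. The case $t=0$ of Theorem 1 is a sumset extractor for polylogarithmic min-entropy with negligible error.

## 9 Privacy Amplification against Memory Tampering

In this model, Alice and Bob share a weak $n$-bit secret of min-entropy $k$. Eve controls the channel, and may also tamper with the whole memory of one party before the protocol starts.

The last section of [ACO23] proves the following reduction. Suppose there is a strong non-malleable extractor for an $(n,k-2r-2\gamma-1)$-source and a $(2r,r-\gamma-1)$-source, with $4\alpha$ output bits and error $\varepsilon$. Then there is a six-round protocol in which:

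- each party uses $2r$ local random bits;
- the key has $0.999(k-2r-\gamma)$ bits and is $2^{-\Omega(r)}$-close to uniform;
- an active attack succeeds with probability at most $\varepsilon+2^{-\Omega(\alpha)}+2^{1-\gamma}$.

Their instantiation needs $k>0.803n$.

**Corollary 8.** *There is a constant $C'$ such that, whenever $(\lambda+\log n)^{C'}\le k\le n$, there is an explicit six-round privacy amplification protocol against memory-tampering active adversaries. It has security error $2^{-\lambda}$ and key length at least $0.99k$, and it uses $\mathrm{poly}(\lambda,\log n)$ local random bits.*

*Proof.* Take $\alpha=\gamma$ to be a large constant multiple of $\lambda+\log n$, and take $\varepsilon=2^{-\lambda-2}$. Let $r$ be a large fixed power of $\lambda+\log n$, and choose $C'$ so that $k\ge1000r$. Theorem 1 with $t=1$, applied to the concatenation of the two sources, supplies the required extractor. The key length is at least $0.999(k-3r)\ge0.99k$. ∎
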